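\documentclass{amsart}
\usepackage{amsmath, amssymb}
\newtheorem{dfs}{Definition}[section]
\newtheorem{lms}[dfs]{Lemma}
\newtheorem{thms}[dfs]{Theorem}
\newtheorem{props}[dfs]{Proposition}
\newtheorem{qus}[dfs]{Question}
\newtheorem{cors}[dfs]{Corollary}
\newtheorem{rems}[dfs]{Remark}
\newcommand{\rc}{\mathrm{rc}}
\newcommand{\mdim}{\mathrm{mdim}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\CP}{\mathrm{C}(X) \rtimes_T \mathbb{Z}}

\begin{document}

\title[Dynamical dimension and comparison]{Dynamical dimension and comparison in the $C^*$-algebra of a homeomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T$ be a homeomorphism of an infinite compact metrisable space $X$. For minimal $T$, the Phillips--Toms formula says that the radius of comparison of $\CP$ is half the mean dimension of $T$. We prove, for every aperiodic $T$, that the radius of comparison is at least half of a larger invariant, the dynamical dimension of Meyerovitch. Up to an additive constant, this holds for every homeomorphism. No markers or Rokhlin towers are assumed.

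For aperiodic $T$, our theorem has these consequences:
\begin{enumerate}
\item[(i)] the radius of comparison is at least half the mean dimension;
\item[(ii)] the opposite inequality can fail, even for an isometry;
\item[(iii)] if the radius of comparison is finite, then $T$ almost embeds in a cubical shift, and embeds if it is distal;
\item[(iv)] if the radius of comparison is zero, then $T$ has the small boundary property.
\end{enumerate}
Statements (i) and (ii) decide both halves of the Phillips--Toms formula for aperiodic homeomorphisms.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

In 1999, Gromov defined the mean dimension of a dynamical system, an invariant which counts parameters per unit of time (\cite{Gr}). Let $T$ be a homeomorphism of a compact metrisable space $X$. For a finite open cover $\mathcal{V}$ of $X$, let $\mathrm{ord}(\mathcal{V},x)$ be one less than the number of members of $\mathcal{V}$ containing $x$. In the form given by Lindenstrauss and Weiss (\cite{LW}), the definition reads
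\[
\mdim(X,T) = \sup_{\mathcal{U}} \ \lim_{n \to \infty} \ \frac{1}{n} \ \min_{\mathcal{V}} \ \max_{x \in X} \ \mathrm{ord}(\mathcal{V},x),
\]
where $\mathcal{U}$ runs over the finite open covers of $X$ and $\mathcal{V}$ over the finite open refinements of $\mathcal{U} \vee T^{-1}\mathcal{U} \vee \cdots \vee T^{-n+1}\mathcal{U}$. The {\it radius of comparison} $\rc(A)$ of a unital $C^*$-algebra $A$, due to Toms (\cite{To}), measures how large a gap between the ranks of two positive elements is needed to make them Cuntz comparable.

Giol and Kerr found the first link between these invariants (\cite{GK}), and Phillips and Toms conjectured an exact formula for minimal systems. Niu proved the upper bound on the radius of comparison (\cite{N}). Hirshberg and Phillips gave lower bounds in terms of a cohomological variant of mean dimension (\cite{HP}), and the sharp lower bound was obtained by OpenAI in 2026 (\cite{OAI}).

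\begin{thms}[Niu, \cite{N}; OpenAI, \cite{OAI}]\label{minimal}
If $T$ is a minimal homeomorphism of an infinite compact metrisable space $X$, then $\rc(\CP) = \frac{1}{2}\mdim(X,T)$.
\end{thms}

Elliott and Niu have since extended the lower bound to free minimal actions of amenable groups with the uniform Rokhlin property (\cite{EN}). Minimal homeomorphisms have that property, but aperiodic ones may lack it. Indeed, there may be an $h$ for which no open set with $h$ disjoint consecutive iterates meets every orbit (\cite{TTY}, \cite{S}); one says that the {\it marker property} fails. Mean dimension can then miss much of the topology of the system. Dranishnikov and Levin constructed an aperiodic isometry, necessarily of mean dimension zero, which embeds in no cubical shift $([0,1]^k)^{\Z}$ (\cite{DL}). Meyerovitch accounted for this example with the {\it dynamical dimension}
\[
\dim(X,T) = \sup_{\mathcal{U}} \ \inf_{\mathcal{V}} \ \sup_{\mu} \int_X \mathrm{ord}(\mathcal{V},x) \, d\mu(x),
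\]
where $\mathcal{V}$ now runs over the finite open refinements of $\mathcal{U}$, and $\mu$ over the invariant probability measures (\cite{M}). One always has $\mdim(X,T) \leq \dim(X,T)$. We are led to ask what is left of Theorem \ref{minimal} without minimality.

\begin{qus}\label{mainq}
Let $T$ be an aperiodic homeomorphism of a compact metrisable space $X$.
\begin{enumerate}
\item[(a)] Which of the two inequalities in Theorem \ref{minimal} remain true?
\item[(b)] Does one have the stronger lower bound $\rc(\CP) \geq \frac{1}{2}\dim(X,T)$?
\end{enumerate}
\end{qus}

We answer both parts. Let $\per(T) \in \N \cup \{\infty\}$ be the least cardinality of an orbit of $T$. Our main result, Theorem \ref{main}, states that every homeomorphism satisfies
\[
\rc(\CP) \geq \frac{1}{2}\dim(X,T) - \frac{3}{\per(T)}.
\]
So (b) has a positive answer, and Theorem \ref{minimal} shows that the factor $1/2$ is optimal. As for (a), the lower bound survives and the upper bound does not: the crossed product by the Dranishnikov--Levin isometry has infinite radius of comparison. We prove no upper bound for the radius of comparison, and in particular we do not show that equality holds in (b).

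The proof uses the torus compression theorem of OpenAI, and Subsection \ref{segments} applies it by the method of \cite{OAI} and \cite{EN}. From those papers we also take the plan of improving a nearly optimal cover by a fixed amount. What is new is a substitute for the missing towers, which we extract from Cuntz comparison itself by means of sequences with a spectral gap. Band-limited functions were brought into mean dimension theory, for a different purpose, by Gutman and Tsukamoto (\cite{GT}).

Section \ref{prelim} fixes our conventions on comparison and crossed products. Section \ref{lower} proves the main theorem, and Section \ref{apps} derives statements (i)--(iv) of the abstract.

\section{Preliminaries}\label{prelim}

Let $A$ be a unital nuclear $C^*$-algebra with a tracial state, and let $a,b$ be positive matrices over $A$. We write $a \precsim b$ if $a$ is a norm limit of elements $v^*bv$, where $v$ is a rectangular matrix over $A$. For a tracial state $\tau$, put
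\[
d_{\tau}(a) = \lim_{n \to \infty} (\tau \otimes \mathrm{Tr})(a^{1/n}),
\]
with $\mathrm{Tr}$ the unnormalised matrix trace. This is the trace of the support projection of $a$, so $d_\tau(a+b) \leq d_\tau(a) + d_\tau(b)$ and $d_\tau(v^*bv) \leq d_\tau(b)$. For $r \geq 0$, the algebra $A$ has {\it $r$-comparison} if $a \precsim b$ whenever $d_\tau(a) + r < d_\tau(b)$ for every tracial state $\tau$. The infimum of these $r$ is $\rc(A) \in [0,\infty]$.

From now on $X$ is a nonempty compact metrisable space, $T$ is a homeomorphism of $X$, and $A = \CP$, with canonical unitary $u$. The letter $\mu$ always denotes an invariant Borel probability measure. Each tracial state on $A$ restricts to such a measure on $\mathrm{C}(X)$. For a function $\varphi$ on $X$ we put
\[
S_n\varphi = \varphi + \varphi \circ T + \cdots + \varphi \circ T^{n-1}.
\]
An open set $U$ is the {\it base of a tower of height $h$} if $U, TU, \ldots, T^{h-1}U$ are disjoint. In that case $\mu(U) \leq 1/h$ for every $\mu$.

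\begin{lms}\label{averages}
Let $\varphi:X \to \R$ be bounded and upper semicontinuous, and let $c > \sup_\mu \int \varphi \, d\mu$. Then $S_n\varphi \leq cn$ on $X$ for all large $n$.
\end{lms}

\begin{proof}
Otherwise there are arbitrarily long orbit segments on which $\varphi$ has average greater than $c$. Their empirical measures accumulate at an invariant measure $\mu$, and $\int \varphi \, d\mu \geq c$ by semicontinuity.
\end{proof}

Each $x \in X$ gives a representation $\pi_x$ of $A$ on $\ell^2(\Z)$, namely
\[
(\pi_x(f)\xi)(t) = f(T^tx)\xi(t), \qquad (\pi_x(u)\xi)(t) = \xi(t-1).
\]
We write $V$ for the shift $\pi_x(u)$, and keep the symbol $\pi_x$ for matrix amplifications. For $l \in \N$ we identify $\ell^2(\Z) \otimes \C^l$ with $\ell^2(\Z)$ by interleaving: the index $(t,i)$, where $0 \leq i < l$, becomes $lt+i$. The unitary
\[
w_l = u \otimes e_{0,l-1} + \sum_{i=0}^{l-2} 1 \otimes e_{i+1,i} \in \mathrm{M}_l(A)
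\]
then satisfies $\pi_x(w_l) = V$ for every $x$. We identify the unit circle with $\R/\Z$, and write $|I|$ for the length of an arc $I$.

\begin{lms}\label{traces}
Let $\varphi \geq 0$ be a continuous function on the circle which is nonzero exactly on an open arc $I$. Then, for every tracial state $\tau$ on $A$,
\[
\big| \, d_\tau(\varphi(w_l)) - l|I| \, \big| \leq 1/\per(T).
\]
\end{lms}

\begin{proof}
Work in the von Neumann algebra of the GNS representation of $\tau$. For $n \in \N \cup \{\infty\}$, let $X_n$ be the Borel set of points whose orbit has cardinality $n$. Its indicator function gives a central projection $z_n$. If $T^j$ fixes no point of $X_n$, then $X_n$ is a countable disjoint union of Borel sets $E$ with $T^jE \cap E = \emptyset$. For these sets $\tau(1_Eu^j) = \tau(1_Eu^j1_E) = 0$, and so $\tau(z_nu^j) = 0$.

Now $w_l^l = u \otimes 1$, and $w_l^j$ has zero diagonal unless $l$ divides $j$. The spectral measure of $w_l$ for the functional $(\tau \otimes \mathrm{Tr})(z_n \, \cdot \,)$, which has mass $l\tau(z_n)$, is therefore invariant under rotation by $1/(ln)$. For $n = \infty$ it is invariant under all rotations. Hence its value on $I$ is within $\tau(z_n)/n$ of $l|I|\tau(z_n)$. Sum over $n \geq \per(T)$.
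\end{proof}

\section{A lower bound for $\rc(\CP)$}\label{lower}

\subsection{Strategy}

We first replace covers by maps $f:X \to [-1,1]^k$ (Proposition \ref{reduce}). The task is to push the coordinates of $f$ to $\pm 1$, keeping fixed those already there, until on average only about $2\rc(A)$ of them remain in $(-1,1)$. It is enough to show that any larger average can be lowered by an amount which does not depend on $f$.

The torus compression theorem can achieve such a saving on a finite orbit segment. Towers are needed twice, first to meet its hypotheses and then to assemble the segments into a function on $X$. To obtain them, we apply a witness of Cuntz comparison to the constant function $1$. This produces a perturbation of $f$ which makes a definite saving on at least one long segment of every orbit (Proposition \ref{orbitwise}). We have no control over the frequency of these segments. But where they are frequent we have already made our saving, and where they are rare the time until the next one serves as a clock, from which we build towers (Proposition \ref{towers}). Using this alternative twice gives the theorem.

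\begin{rems} {\rm
We have not tried to optimise the constant $3$ in Theorem \ref{main}, which disappears in the aperiodic case. For $T = \mathrm{id}$ the theorem gives $\rc(\mathrm{C}(X \times S^1)) \geq \frac{1}{2}\dim(X) - 3$. This agrees with the bound of Phillips for commutative algebras (\cite{P}).}
\end{rems}

\subsection{Notation and background}

For an arc $I$, let $\Pi_I$ be the corresponding spectral projection of $V$. It commutes with translations, and $\overline{\Pi_I\xi} = \Pi_{-I}\overline{\xi}$. The pointwise product of sequences in the ranges of $\Pi_I$ and $\Pi_J$ lies in the range of $\Pi_{I+J}$.

\begin{thms}[Kahane, \cite{K}; Beurling, \cite{B}]\label{beurling}
Let $\Lambda \subseteq \Z$, and let $I$ be an arc such that
\[
\lim_{n \to \infty} \ \max_{j \in \Z} \ \frac{\#(\Lambda \cap [j,j+n))}{n} < |I|.
\]
Then there is a constant $C$ such that $\|\xi\| \leq C\|\Pi_I\xi\|$ for every $\xi \in \ell^2(\Z)$ supported in $\Lambda$.
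\end{thms}

Call a set of integers {\it $(\theta,M)$-sparse} if it has at most $\theta M$ points in each block $[jM,(j+1)M)$, $j \in \Z$. When $\theta < |I|$, a single constant $C$ serves for all $(\theta,M)$-sparse sets. To see this, translate the countably many finite $(\theta,M)$-sparse sets by multiples of $M$ so that no two meet a common block, and apply the theorem to their union.

For $p \in \N$, put $Q_p = [-1,1]^{2p+1}$. The factors of a power of $Q_p$ are called {\it slots}. The next result is Theorem 1.3 of the companion preprint to \cite{OAI}. We quote it as recorded in \cite{EN}.

\begin{thms}[Torus compression; OpenAI, see Theorem 3.1 of \cite{EN}]\label{torus}
For each $p \in \N$ there are a smoothly embedded $2p$-torus $\mathbb{L}$ in the interior of $Q_p$ and a rank $p$ subbundle $H$ of $\mathbb{L} \times \C^{2p}$ with the following property. Let $Y$ be compact and metrisable, let $n \in \N$ and $0 < a < 1/16$, and let $\Phi:Y \to Q_p^n$ be continuous. Let $\mathcal{T}$ be the space of pairs $(y,z) \in Y \times ([-2,2]^{2p+1})^n$ such that $z$ has at most $an$ nonzero slots and $\Phi(y) - z \in \mathbb{L}^n$. Suppose that the bundle over $\mathcal{T}$ with fibres
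\[
\bigoplus_{j=1}^n H_{\Phi_j(y) - z_j}
\]
embeds in a trivial complex bundle of rank less than $2pn$. Then there are $n' \in \N$ and a continuous map $\Xi:Y^{n'} \to Q_p^{nn'}$ such that, at each point of $Y^{n'}$:
\begin{enumerate}
\item[(i)] $\Xi$ agrees with $\Phi \times \cdots \times \Phi$ in every slot in which the latter lies in $\partial Q_p$;
\item[(ii)] at least $ann'/8$ slots of $\Xi$ lie in $\partial Q_p$.
\end{enumerate}
\end{thms}

The {\it carrier} of a point of a simplicial complex is the smallest closed simplex containing it.

\begin{lms}[Lemma 4.3 of \cite{EN}, after \cite{OAI}]\label{packets}
Let $K$ be a finite simplicial complex whose vertices are coloured by $1,\ldots,m+1$, with distinct colours on each simplex. Let $p \in \N$ and $G = \lfloor (m+1)/(2p+2) \rfloor$. There are continuous maps $\phi_1,\ldots,\phi_G:K \to Q_p$ with the following property. Suppose that $y:Y \to K$ and $v_1,\ldots,v_G:Y \to Q_p$ are continuous, and that $v_\ell = \phi_\ell \circ y$ wherever $\phi_\ell \circ y$ lies in $\partial Q_p$. Then there is a continuous map $\tilde{y}:Y \to K$ such that, at each point of $Y$, the carrier of $\tilde{y}$ is contained in that of $y$ and has dimension at most
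\[
m - \#\{\ell : v_\ell \in \partial Q_p\}.
\]
\end{lms}

\subsection{Reduction to maps into cubes}

All maps into cubes below are continuous.

\begin{dfs}\label{compression}
Let $f:X \to [-1,1]^k$.
\begin{enumerate}
\item[(i)] Let $\nu^\circ_f(x)$ be the number of $i$ with $|f_i(x)| < 1$, and let $\nu_f(x)$ be the number of $i$ such that $x$ lies in the closure of $\{|f_i| < 1\}$.
\item[(ii)] Put $\Delta(f) = \sup_\mu \int \nu_f \, d\mu$.
\item[(iii)] Say that $g:X \to [-1,1]^k$ is a compression of $f$, written $g \sqsubseteq f$, if $g_i(x) = f_i(x)$ whenever $|f_i(x)| = 1$.
\end{enumerate}
\end{dfs}

The function $\nu_f$ is upper semicontinuous. The relation $\sqsubseteq$ is transitive, and $g \sqsubseteq f$ implies $\nu^\circ_g \leq \nu_g \leq \nu_f$. For $0 < \kappa \leq 1$, define
\[
c_\kappa(s) = \max\{-1,\min\{1,s/\kappa\}\},
\]
and apply $c_\kappa$ to vectors coordinatewise. For any continuous $f:X \to \R^k$ we have
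\begin{equation}\label{crush}
\nu_{c_\kappa \circ f}(x) \leq \#\{i : |f_i(x)| \leq \kappa\}.
\end{equation}

\begin{props}\label{reduce}
Suppose that $\inf\{\Delta(g) : g \sqsubseteq f\} \leq D$ for every $k$ and every $f:X \to [-1,1]^k$. Then $\dim(X,T) \leq D$.
\end{props}

\begin{proof}
Let $\mathcal{U} = \{U_1,\ldots,U_k\}$ be an open cover, and choose closed sets $E_i \subseteq U_i$ covering $X$. Choose $f$ with $f_i = 1$ on $E_i$ and $f_i = -1$ off $U_i$, and let $g \sqsubseteq f$. Triangulate $[-1,1]^k$ so that its faces are subcomplexes and the open stars of the vertices have diameter less than $1$. The nonempty preimages of these stars under $g$ form an open cover $\mathcal{V}$. Since $g(x)$ lies in a face of dimension $\nu^\circ_g(x)$, we have $\mathrm{ord}(\mathcal{V},x) \leq \nu_g(x)$.

Each member of $\mathcal{V}$ meets some $E_i$. Then $g_i > 0$ on that member, which is therefore contained in $U_i$. So $\mathcal{V}$ refines $\mathcal{U}$.
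\end{proof}

\subsection{Sequences with a spectral gap}

A real signal with no low frequencies must change sign often. This principle goes back to Sturm and Hurwitz (see \cite{ErN}). We need the following robust version of it.

\begin{lms}\label{gap}
Let $0 < \theta \leq 1/2$ and $0 < \beta < 1/2$, and let $M \geq 10/\beta$ be an integer. Put
\[
J = [-\beta/2,\beta/2], \qquad I = [-\beta/2,(\theta+\beta)/2].
\]
There is a constant $C>0$ with the following property. Let $\psi \in \ell^2(\Z)$ have $(\theta,M)$-sparse support, put $\xi = \mathrm{Re}\,\psi$, and let $\sigma:\Z \to [-1,1]$. If the set
\[
\Gamma = \{ j \in \Z : \sigma(j)\xi(j) \neq -|\xi(j)| \}
\]
is $(\beta/10,M)$-sparse, then $\|\psi\| \leq C(\|\Pi_I\psi\| + \|\Pi_J(\sigma\psi)\|)$.
\end{lms}

\begin{proof}
Put $e = \|\Pi_I\psi\| + \|\Pi_J(\sigma\psi)\|$. The constants $C_i$ below depend only on $\theta$, $\beta$, and $M$. Since $J \subseteq I$ and $\Pi_J$ commutes with conjugation,
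\[
\|\Pi_J\xi\| \leq e, \qquad \|\Pi_J(\sigma\xi)\| \leq e.
\]

We first estimate $\xi$ off $\Gamma$. Let $J_0 = [-\beta/8,\beta/8]$, and fix $\omega$ in the range of $\Pi_{J_0}$ with $\omega(0) = 1$. For $j \notin \Gamma$, the set $\Gamma \cup \{j\}$ is $(\beta/5,M)$-sparse, and $\beta/5 < |J_0|$. Consider the restriction map from the range of $\Pi_{J_0}$ to $\ell^2(\Gamma \cup \{j\})$. By Theorem \ref{beurling}, its adjoint is bounded below, uniformly in $\Gamma$ and $j$. So the range of $\Pi_{J_0}$ contains a sequence $\chi_j$ with
\[
\chi_j(j) = 1, \qquad \chi_j|_\Gamma = 0, \qquad \|\chi_j\| \leq C_1.
\]
Put $\varphi_j(i) = |\chi_j(i)\omega(i-j)|^2$. This sequence is nonnegative, vanishes on $\Gamma$, and lies in the range of $\Pi_J$. Since $-\sigma\xi = |\xi|$ off $\Gamma$, we get
\[
|\xi(j)| \leq -\langle \sigma\xi,\varphi_j \rangle = -\langle \Pi_J(\sigma\xi),\varphi_j \rangle \leq C_1^2 \sum_{i \in \Z} |\Pi_J(\sigma\xi)(i)| \, |\omega(i-j)|^2.
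\]
As $|\omega|^2$ is summable, Young's inequality gives $\|\xi 1_{\Z \setminus \Gamma}\| \leq C_2e$.

Next, Theorem \ref{beurling} for $\Gamma$ and $J$ yields
\[
\|\xi 1_\Gamma\| \leq C_3\|\Pi_J(\xi 1_\Gamma)\| \leq C_3(e + C_2e).
\]
Thus $\|\xi\| \leq C_4e$. Finally, $\psi = 2\xi - \overline{\psi}$, so
\[
\|\Pi_{-I}\psi\| \leq 2\|\xi\| + \|\Pi_I\psi\| \leq (2C_4+1)e.
\]
The arc $I \cup (-I)$ has length $\theta + \beta > \theta$. Apply Theorem \ref{beurling} to this arc and the support of $\psi$.
\end{proof}

\subsection{A saving on every orbit}

The following hypotheses remain in force up to and including Proposition \ref{drop}. The algebra $A$ has $r$-comparison, and $r' = r + 3/\per(T)$. We are given $f:X \to [-1,1]^k$ and numbers $d,D$ with
\begin{equation}\label{standing}
2r' < d \leq D \leq k/2, \qquad \Delta(f) < D.
\end{equation}
We put $\eta = (d-2r')/12$. By Lemma \ref{averages}, there is an integer $M_0 \geq 10/\eta$ such that
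\begin{equation}\label{uniform}
S_n\nu_f \leq Dn, \qquad \forall n \geq M_0.
\end{equation}

\begin{props}\label{orbitwise}
For every integer $M \geq M_0$ there is $g \sqsubseteq f$ such that the open set
\[
\{x \in X : S_M\nu_g(x) \leq (D - \eta/10)M\}
\]
meets every orbit.
\end{props}

\begin{proof}
The set is open because $S_M\nu_g$ is upper semicontinuous and integer valued. Put $\theta = D/k$ and $\beta = \eta/k$. Let $I$, $J$, and $C$ be given by Lemma \ref{gap} for $\theta$, $\beta$, and the block length $kM$. Fix $0 < \epsilon < \min\{1/20,1/(12C)\}$.

\vspace{2mm}
\noindent
{\it Step 1.} We construct a positive element of large rank. Let $\rho$ and $\sigma$ be the diagonal elements of $\mathrm{M}_k(\mathrm{C}(X))$ with entries
\[
\rho_i = c_{1/4} \circ (1/2 - |f_i|)_+, \qquad \sigma_i = c_{1/8} \circ f_i.
\]
Thus $\rho_i = 1$ where $|f_i| \leq 1/4$, and $\rho_i = 0$ where $|f_i| \geq 1/2$. Choose continuous functions $q_I,q_J$ from the circle to $[0,1]$, equal to $1$ on $I$ and $J$ respectively, and nonzero exactly on open arcs of lengths $|I| + \beta/2$ and $|J| + \beta/2$. In $\mathrm{M}_k(A)$, put
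\[
y = (1-\rho)^2 + \rho \, q_I(w_k)^2 \rho + \rho\sigma \, q_J(w_k)^2 \sigma\rho, \qquad b = (1 - \epsilon^{-2}y)_+.
\]

Let $z(x) = \#\{i : |f_i(x)| \leq 1/4\}$, and let $\tau$ be a tracial state with associated measure $\mu$. The support of $b$ contains the kernel of $y$. Since $k|I| = D/2 + \eta$ and $k|J| = \eta$, Lemma \ref{traces} gives
\[
d_\tau(b) \geq k - d_\tau(y) \geq \int z \, d\mu - \frac{D}{2} - 3\eta - \frac{2}{\per(T)}.
\]
The set $O_0 = \{S_Mz < (D-\eta)M\}$ is open, and
\[
\int z \, d\mu = \frac{1}{M}\int S_Mz \, d\mu \geq D - \eta - k\mu(O_0).
\]
Let $b_0 \in \mathrm{M}_k(\mathrm{C}(X))$ be the unit multiplied by a nonnegative function which is nonzero exactly on $O_0$. Then, for every $\tau$,
\[
d_\tau(b \oplus b_0) \geq \frac{D}{2} - 4\eta - \frac{2}{\per(T)} \geq r + 2\eta + \frac{1}{\per(T)}.
\]

\vspace{2mm}
\noindent
{\it Step 2.} We extract a function from comparison. Let $q$ be a continuous function from the circle to $[0,1]$ which equals $1$ at the identity and is nonzero exactly on an open arc of length at most $\eta$. Lemma \ref{traces} and $r$-comparison give $q(u) \precsim b \oplus b_0$. Choose columns $v,v_0 \in \mathrm{M}_{k,1}(A)$ with
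\begin{equation}\label{witness}
\|v^*bv + v_0^*b_0v_0 - q(u)\| < 1/4.
\end{equation}
Put $s = b^{1/2}v$. By the definition of $b$, we have $s^*ys \leq \epsilon^2s^*s$. Choose a finite sum $s' = \sum_{|n| \leq R} s_nu^n$, with $s_n \in \mathrm{C}(X,\C^k)$, such that $\|s - s'\| < \epsilon$. Define
\[
\varphi = \sum_{|n| \leq R} s_n, \qquad \psi = \rho\varphi, \qquad \xi = \mathrm{Re}\,\psi.
\]
Call a coordinate $i$ {\it favourable} at $x$ if $\sigma_i(x)\xi_i(x) \neq -|\xi_i(x)|$.

\vspace{2mm}
\noindent
{\it Claim:} Every orbit which misses $O_0$ has a segment of length $M$ along which there are, in total, more than $\eta M/10$ favourable coordinates.

\vspace{2mm}
Let the orbit of $x$ miss $O_0$, so that $\pi_x(b_0) = 0$. Write $1_N$ for the indicator function of $\{0,\ldots,N-1\}$. By Fej\'er's theorem, $\langle q(V)1_N,1_N \rangle/N \to 1$. So (\ref{witness}) gives, for large $N$,
\[
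\tfrac{4}{5}\sqrt{N} \leq \|\pi_x(s)1_N\| \leq \tfrac{6}{5}\sqrt{N}.
\]
Let $\varphi_N$ and $\psi_N$ be the sequences $t \mapsto 1_N(t)\varphi(T^tx)$ and $t \mapsto 1_N(t)\psi(T^tx)$. The sequence $\pi_x(s')1_N$ agrees with $\varphi_N$ except within distance $R$ of $0$ and $N$, and the norm of their difference is bounded independently of $N$. Hence $\|\varphi_N - \pi_x(s)1_N\| \leq \epsilon\sqrt{N}$ for large $N$. Since $\|y\| \leq 3$, it follows that
\[
\|\pi_x(y)^{1/2}\varphi_N\| \leq \left(\tfrac{6}{5} + \sqrt{3}\right)\epsilon\sqrt{N} \leq 3\epsilon\sqrt{N}.
\]
After interleaving, the three summands of $y$ show that each of
\[
\|\varphi_N - \psi_N\|, \qquad \|\Pi_I\psi_N\|, \qquad \|\Pi_J\pi_x(\sigma)\psi_N\|
\]
is at most $3\epsilon\sqrt{N}$. Therefore
\[
\|\psi_N\| \geq \left(\tfrac{4}{5} - 4\epsilon\right)\sqrt{N} > \tfrac{1}{2}\sqrt{N} > C\big(\|\Pi_I\psi_N\| + \|\Pi_J\pi_x(\sigma)\psi_N\|\big).
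\]
The support of $\psi_N$ is $(\theta,kM)$-sparse by (\ref{uniform}). So the set $\Gamma$ of Lemma \ref{gap} cannot be $(\beta/10,kM)$-sparse. Its points correspond to favourable coordinates, and the claim follows.

\vspace{2mm}
\noindent
{\it Step 3.} We perturb $f$. Put $f^\flat = 2c_{1/4} \circ f - c_{1/8} \circ f$. Each $f^\flat_i$ is pointwise a nonnegative multiple of $\sigma_i$. It vanishes where $|\sigma_i| < 1$, and equals the sign of $f_i$ where $|f_i| \geq 1/4$. Choose $\lambda > 0$ with $\lambda|\xi_i| \leq 1/2$ for all $i$, and put
\[
f' = f^\flat + \lambda\xi, \qquad z'(x) = \#\{i : f'_i(x) = 0\}.
\]
Then $f'_i = f_i$ where $|f_i| = 1$, and $f'_i$ can vanish only where $|f_i| \leq 1/4$. In particular, $z' \leq z \leq \nu_f$.

Suppose that $i$ is favourable at $x$. Then $\xi_i(x) \neq 0$, so $|f_i(x)| < 1/2$ and $i$ is counted by $\nu_f(x)$. Moreover, either $|\sigma_i(x)| < 1$ or $\sigma_i(x)$ is the sign of $\xi_i(x)$. In both cases $f'_i(x) \neq 0$. By (\ref{uniform}) and the claim, every orbit which misses $O_0$ contains a point at which
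\[
S_Mz' \leq (D - \eta/10)M.
\]
This inequality also holds on $O_0$, so it holds somewhere on every orbit.

For $n \in \N$, let $z_n(x) = \#\{i : |f'_i(x)| \leq 1/n\}$ and $O_n = \{S_Mz_n \leq (D-\eta/10)M\}$. The open sets $\bigcup_{t \in \Z} T^tO_n$ increase to $X$, so one of them equals $X$. For that $n$, the map $g = c_{1/n} \circ f'$ is as required, by (\ref{crush}).
\end{proof}

\subsection{Savings or towers}

Put $\gamma = \eta/40$. The essential point in the next proposition is that $\gamma$ does not depend on $h$. The function $\vartheta$ in the proof is a variant of the function used by Lindenstrauss in his topological Rokhlin lemma (\cite{L}).

\begin{props}\label{towers}
Let $h \in \N$ and $0 < \epsilon < 1$. There are $g \sqsubseteq f$, a base $U$ of a tower of height $h$, and an open set $B$ with $\overline{B} \subseteq U$, such that
\[
\int \nu_g \, d\mu \leq D - \gamma\big(1 - \epsilon - h\mu(B)\big), \qquad \forall \mu.
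\]
\end{props}

\begin{proof}
Choose an irrational $\alpha$ with $(1-\epsilon)/h < \alpha < 1/h$. Let $W = (0,\alpha) \subseteq \R/\Z$, and let $W_0$ be an open arc with $\overline{W_0} \subseteq W$ and $|W_0| > (1-\epsilon)/h$. By uniform equidistribution, there is $M \geq \max\{h,M_0\}$ such that every orbit segment of length $M$ of the rotation by $\alpha$ visits $W_0$ at least $(1-\epsilon)M/h$ times. Let $g$ be given by Proposition \ref{orbitwise} for this $M$, and let $O$ be the open set appearing there.

By compactness, there are open sets $O_1,O_2,O_3$ and $R \in \N$ with
\[
\overline{O_1} \subseteq O_2, \qquad \overline{O_2} \subseteq O_3, \qquad \overline{O_3} \subseteq O, \qquad X = \bigcup_{t=0}^R T^{-t}O_1.
\]
Choose a continuous $q:X \to [0,R+2]$ which is $0$ on $O_1$ and $R+2$ off $O_2$, and put
\[
\vartheta(x) = -\min_{t \geq 0}\big(t + q(T^tx)\big).
\]
The minimum is at most $R$ and is attained at some $t \leq R$, so $\vartheta$ is continuous. From $-\vartheta(x) = \min\{q(x),1-\vartheta(Tx)\}$ we obtain
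\begin{equation}\label{clock}
\vartheta(Tx) = \vartheta(x) + 1, \qquad \forall x \notin O_2.
\end{equation}
Reading $\alpha\vartheta$ modulo $1$, define
\begin{align*}
U &= \{x : \alpha\vartheta(x) \in W, \text{ and } T^tx \notin \overline{O_2} \text{ for } 0 \leq t < h\},\\
B &= \{x : \alpha\vartheta(x) \in W_0, \text{ and } T^tx \notin \overline{O_3} \text{ for } 0 \leq t < h\}.
\end{align*}
These sets are open, and $\overline{B} \subseteq U$. Since $W + t\alpha$ misses $W$ for $0 < t < h$, equation (\ref{clock}) shows that $U$ is the base of a tower of height $h$.

Let $E = \bigcup_{0 \leq t < 2M} T^{-t}O$. Off $E$ we have $S_M1_B \geq (1-\epsilon)M/h$, by (\ref{clock}) and the choice of $M$. Integration gives
\begin{equation}\label{coverage}
h\mu(B) \geq 1 - \epsilon - \mu(E).
\end{equation}

Now fix $x \in X$. Let $t_1$ be the first time $t \geq 0$ at which $T^tx \in O$, and let $t_{j+1}$ be the first such time with $t \geq t_j + 2M$. Let $j_N$ be the number of $t_j$ below $N$. Each $t \geq 0$ with $T^tx \in E$ is at distance less than $2M$ from some $t_j$, so
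\[
S_N1_E(x) \leq 4M(j_N+1).
\]
The average of $\nu_g$ over $[t_j,t_j+M)$ is at most $D - \eta/10$. The gaps between these intervals have length at least $M$, so by (\ref{uniform}) the average over each gap is at most $D$. Hence
\[
S_N\nu_g(x) \leq DN - \frac{\eta}{10}Mj_N + C' \leq DN - \gamma S_N1_E(x) + C'',
\]
where $C'$ and $C''$ do not depend on $x$ or $N$. Integrate, divide by $N$, and let $N \to \infty$. We get $\int \nu_g \, d\mu \leq D - \gamma\mu(E)$, and (\ref{coverage}) completes the proof.
\end{proof}

\subsection{Finite orbit segments}\label{segments}

The bundle embedding in the next lemma is constructed as in \cite{OAI} and \cite[Section 6]{EN}.

\begin{lms}\label{slots}
Let $p,G,h \in \N$ and $0 < a < 1/16$ satisfy $(1-2a)pG > r'h$. Let $U$ be the base of a tower of height $h$, let $o \in \partial Q_p$, and let $F_1,\ldots,F_G:X \to Q_p$ be equal to $o$ off $U$. For $j \geq 0$, define $\Phi_{j\ell}:X \to Q_p$ by
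\[
\Phi_{j\ell}(x) = o + \sum_{jh \leq t < (j+1)h} \big(F_\ell(T^tx) - o\big).
\]
Then, for arbitrarily large $N$, there are maps $\Xi_{j\ell}:X \to Q_p$, for $0 \leq j < N$ and $1 \leq \ell \leq G$, such that at each point of $X$:
\begin{enumerate}
\item[(i)] $\Xi_{j\ell} = \Phi_{j\ell}$ if $\Phi_{j\ell}$ lies in $\partial Q_p$;
\item[(ii)] at least $aGN/8$ of the $\Xi_{j\ell}$ lie in $\partial Q_p$.
\end{enumerate}
\end{lms}

\begin{proof}
The sum defining $\Phi_{j\ell}(x)$ has at most one nonzero term, so $\Phi_{j\ell}$ does take values in $Q_p$. Let $\mathbb{L}$ and $H$ be as in Theorem \ref{torus}. A tubular neighbourhood and a cutoff function give a continuous $\Theta:Q_p \to \mathrm{M}_{2p}(\C)_+$ of rank at most $p$ which vanishes on $\partial Q_p$, is projection valued near $\mathbb{L}$, and is the projection onto $H$ on $\mathbb{L}$. Choose $\kappa > 0$ such that $\Theta(y')$ is a projection, and is injective on $H_y$, whenever $y \in \mathbb{L}$ and $\|y'-y\| < \kappa$. Let $\chi(z) = (\kappa - \|z\|)_+$ for $z \in \R^{2p+1}$.

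The element $P = \bigoplus_\ell \Theta \circ F_\ell$ of $\mathrm{M}_{2pG}(\mathrm{C}(X))$ vanishes off $U$, so $d_\tau(P) \leq pG/h$ for every $\tau$. Choose $\varrho$ with
\[
pG/h + r' < \varrho < 2(1-a)pG/h,
\]
an integer $l > \varrho$, and a continuous $q \geq 0$ on the circle which is nonzero exactly on an open arc of length $\varrho/l$. By Lemma \ref{traces}, $P \precsim q(w_l)$. So there is a rectangular matrix $v = \sum_{|n| \leq R} v_nu^n$, with coefficients over $\mathrm{C}(X)$, such that
\[
\|v^*q(w_l)v - P\| < 1/2.
\]

Fix $\delta > 0$ with $\delta\|v\|^2 < 1/2$. Compress $\pi_x(q(w_l)) = q(V)$ to the sequences supported in the times $[-R,Nh+R)$. The result is a Toeplitz matrix of size $l(Nh+2R)$ which does not depend on $x$. Let $W_N$ be its spectral projection for $[\delta,\infty)$. By Szeg\H{o}'s theorem (\cite{GS}), the eigenvalue distribution of these matrices converges weakly to the distribution of $q$. Hence
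\[
\mathrm{rank}(W_N) \leq \varrho Nh + o(N).
\]
Suppose that $\xi$ is supported in the times $[0,Nh)$ and that $\pi_x(P)\xi = \xi$. If $W_N\pi_x(v)\xi = 0$, then
\[
\tfrac{1}{2}\|\xi\|^2 \leq \langle q(V)\pi_x(v)\xi,\pi_x(v)\xi \rangle \leq \delta\|v\|^2\|\xi\|^2,
\]
and so $\xi = 0$.

Put $n = GN$, and let $\mathcal{T}$ be the space of Theorem \ref{torus} for $Y = X$ and $\Phi = (\Phi_{j\ell})_{j < N, \, \ell \leq G}$. Let $\zeta = (\zeta_{j\ell}) \in (\C^{2p})^n$ be a vector in the fibre over $(x,z) \in \mathcal{T}$. Define a sequence $\xi$, supported in the times $[0,Nh)$, by
\[
\xi(t) = \big( \chi(z_{j\ell}) \, \Theta(F_\ell(T^tx)) \, \zeta_{j\ell} \big)_{\ell=1}^G, \qquad jh \leq t < (j+1)h.
\]
If $\chi(z_{j\ell}) \neq 0$, then $\Theta(\Phi_{j\ell}(x))$ is a projection which is injective on the summand containing $\zeta_{j\ell}$. In that case $\Theta(F_\ell(T^tx))$ equals this projection for exactly one $t \in [jh,(j+1)h)$, and vanishes for the others. Thus $\pi_x(P)\xi = \xi$. Moreover, $\xi = 0$ forces $\zeta$ to be supported in the slots with $z_{j\ell} \neq 0$, of which there are at most $an$.

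A Vandermonde matrix gives a linear map $\Lambda:(\C^{2p})^n \to \C^{2p\lfloor an \rfloor}$ which kills no nonzero vector supported in at most $an$ slots. The continuous bundle map
\[
\zeta \mapsto \big(W_N\pi_x(v)\xi, \ \Lambda\zeta\big)
\]
is therefore injective on every fibre. Its target is trivial, of rank at most $\varrho Nh + 2apGN + o(N)$. For large $N$ this is less than $2pGN = 2pn$.

Fix such an $N$ and apply Theorem \ref{torus}. Compose the resulting map with
\[
x \mapsto (x,T^{Nh}x,\ldots,T^{(n'-1)Nh}x).
\]
Since $\Phi_{j+N,\ell} = \Phi_{j\ell} \circ T^{Nh}$, we obtain (i) and (ii) with $n'N$ in place of $N$. Concatenation along the orbit gives them for every multiple of $n'N$.
\end{proof}

For $L \in \N$, write $f^{(L)} = (f,f \circ T,\ldots,f \circ T^{L-1})$. This is a map into $[-1,1]^{kL}$.

\begin{props}\label{window}
There is $\delta_1 > 0$, depending only on $k$, $d$, and $r'$, such that for arbitrarily large $L$ there is $\Psi \sqsubseteq f^{(L)}$ with $\nu^\circ_\Psi \leq (D-\delta_1)L$ on $X$.
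\end{props}

\begin{proof}
Since $d > 2r'$, we can choose $p \in \N$ and $0 < a < 1/16$, depending only on $d$ and $r'$, with $(1-2a)pd/(2p+3) > r'$. Put
\[
c = \frac{ad}{8(2p+3)}, \qquad \epsilon = \frac{c}{16k}, \qquad \delta_1 = \min\{c/2,\gamma\epsilon\}.
\]
Choose $h \geq M_0$ so large that, with $m = \lfloor Dh \rfloor$ and $G = \lfloor (m+1)/(2p+2) \rfloor$, one has $G \geq dh/(2p+3)$. Then
\[
(1-2a)pG > r'h, \qquad aG/(8h) \geq c, \qquad G \leq kh.
\]
Let $g$, $U$, and $B$ be given by Proposition \ref{towers} for $h$ and $\epsilon$. It is enough to find $\Psi \sqsubseteq g^{(L)}$ with the stated bound.

\vspace{2mm}
\noindent
{\it Step 1.} We construct $\Psi$. By (\ref{uniform}), the map $g^{(h)}$ takes values in the $m$-skeleton of the cube $[-1,1]^{kh}$. Let $K$ be the barycentric subdivision of this skeleton. Give the barycentre of an $s$-dimensional face the colour $s+1$, and let $\phi_1,\ldots,\phi_G$ be as in Lemma \ref{packets}.

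Choose disjoint open intervals $(\alpha_i,\beta_i) \subseteq (0,1)$, one for each of the $kh$ coordinates. Let $\lambda$ be a self-map of the cube which acts in coordinate $i$ by a continuous function equal to $-1$ on $[-1,\alpha_i]$ and to $1$ on $[\beta_i,1]$. The coordinates of a point in an $s$-simplex of $K$ take at most $s$ distinct values in $(0,1)$. So the image of that point under $\lambda$ has at most $s$ coordinates in $(-1,1)$.

Choose continuous functions $\omega,\omega':X \to [0,1]$, vanishing off $U$, such that $\omega = 1$ on $B$ and $\omega' = 1$ on the closed support of $\omega$. Fix $o \in \partial Q_p$, and apply Lemma \ref{slots} to
\[
F_\ell = o + \omega' \cdot (\phi_\ell \circ g^{(h)} - o).
\]
We obtain maps $\Xi_{j\ell}$ for an arbitrarily large $N$. Put $L = Nh$.

Let $0 \leq t \leq L-h$ and $j = \lfloor t/h \rfloor$. On $Y_t = T^{-t}(\mathrm{supp}\,\omega)$ we have $\Phi_{j\ell} = \phi_\ell \circ g^{(h)} \circ T^t$. Lemma \ref{packets} therefore applies on $Y_t$, with $y = g^{(h)} \circ T^t$ and $v_\ell = \Xi_{j\ell}$, and gives a map $\tilde{y}_t:Y_t \to K$. By the inclusion of carriers, $\lambda \circ \tilde{y}_t$ retains every coordinate of $g^{(h)} \circ T^t$ which equals $\pm 1$.

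Define $\Psi(x)$ from $g^{(L)}(x)$ as follows. For each $0 \leq t \leq L-h$ with $\omega(T^tx) > 0$, replace the block of times $[t,t+h)$ by
\[
(1-\omega(T^tx)) \, g^{(h)}(T^tx) + \omega(T^tx) \, \lambda(\tilde{y}_t(x)).
\]
These blocks are disjoint, and each change tends to zero with $\omega(T^tx)$. So $\Psi$ is continuous, and $\Psi \sqsubseteq g^{(L)}$.

\vspace{2mm}
\noindent
{\it Step 2.} We estimate $\nu^\circ_\Psi(x)$ in two ways. Let $n_B$ be the number of $t \in [0,L-h]$ with $T^tx \in B$, and put $e = 1 - n_B/N$. These times give $n_B$ distinct values of $j$. The other values of $j$ account for $eGN$ slots, so at least $(a/8-e)GN$ of the slots belonging to these $n_B$ values satisfy $\Xi_{j\ell}(x) \in \partial Q_p$. The $n_B$ corresponding blocks leave $eL$ times uncovered. Hence
\begin{equation}\label{first}
\nu^\circ_\Psi(x) \leq mn_B - (a/8-e)GN + keL \leq (D - c + 2ke)L.
\end{equation}

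On the other hand, $\nu_g - \gamma h1_B$ is upper semicontinuous, and its integral against every $\mu$ is at most $D - \gamma(1-\epsilon)$. Also $S_L1_B(x) \leq n_B + 1$. If $N$ is large enough, then Lemma \ref{averages} gives, for every $x$,
\begin{equation}\label{second}
\nu^\circ_\Psi(x) \leq S_L\nu_g(x) \leq \big(D - \gamma(e-3\epsilon)\big)L.
\end{equation}
Use (\ref{first}) when $e \leq 4\epsilon$, and (\ref{second}) when $e > 4\epsilon$.
\end{proof}

\subsection{The main theorem}

\begin{props}\label{drop}
There is $\delta > 0$, depending only on $k$, $d$, and $r'$, such that some compression $f'$ of $f$ satisfies $\Delta(f') \leq D - \delta$.
\end{props}

\begin{proof}
Let $\delta_1$, $L \geq M_0$, and $\Psi = (\Psi_0,\ldots,\Psi_{L-1})$ be given by Proposition \ref{window}, where $\Psi_t:X \to [-1,1]^k$. Put $n = 1 + \lceil 8k/\gamma \rceil$. Let $g$, $U$, and $B$ be given by Proposition \ref{towers} for $h = nL$ and $\epsilon = 1/4$. Choose a continuous $\omega:X \to [0,1]$ which is $1$ on $B$ and $0$ off $U$. Define $\tilde{f}$ by
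\[
\tilde{f}(T^tx) = (1-\omega(x)) \, g(T^tx) + \omega(x) \, \Psi_t(x), \qquad x \in U, \ 0 \leq t < L,
\]
and by $\tilde{f} = g$ elsewhere. Then $\tilde{f}$ is continuous and $\tilde{f} \sqsubseteq f$. Fix $\mu$.

Suppose first that $h\mu(B) \leq 1/2$. The maps $\tilde{f}$ and $g$ agree off a set of measure at most $1/n$, so
\[
\int \nu^\circ_{\tilde{f}} \, d\mu \leq \int \nu_g \, d\mu + \frac{k}{n} \leq D - \frac{\gamma}{4} + \frac{\gamma}{8}.
\]

Suppose next that $h\mu(B) > 1/2$. Over an orbit segment of length $L$ starting in $B$, the average of $\nu^\circ_{\tilde{f}}$ is at most $D - \delta_1$. The gaps between such segments have length at least $L$, so by (\ref{uniform}) the average over each gap is at most $D$. Summing along orbits and integrating, as in the proof of Proposition \ref{towers}, we get
\[
\int \nu^\circ_{\tilde{f}} \, d\mu \leq D - \delta_1L\mu(B) \leq D - \frac{\delta_1}{2n}.
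\]

Put $\delta = \min\{\gamma/8,\delta_1/(2n)\}$ and $f' = c_{1/2} \circ \tilde{f}$. Then $f' \sqsubseteq f$, and $\nu_{f'} \leq \nu^\circ_{\tilde{f}}$ by (\ref{crush}).
\end{proof}

\begin{thms}\label{main}
Let $T$ be a homeomorphism of a nonempty compact metrisable space $X$. Then
\[
\rc(\CP) \geq \frac{1}{2}\dim(X,T) - \frac{3}{\per(T)}.
\]
In particular, $\rc(\CP) \geq \frac{1}{2}\dim(X,T)$ if $T$ is aperiodic.
\end{thms}

\begin{proof}
We may assume that $\rc(A)$ is finite. Let $r > \rc(A)$ and $r' = r + 3/\per(T)$. By Proposition \ref{reduce}, it suffices to prove that every $f:X \to [-1,1]^k$ satisfies
\begin{equation}\label{cubeform}
d := \inf\{\Delta(g) : g \sqsubseteq f\} \leq 2r'.
\end{equation}
Appending coordinates which are identically $1$ does not change $d$, so we may assume that $d + 1 \leq k/2$.

Suppose that $d > 2r'$. Let $\delta$ be given by Proposition \ref{drop} for $k$, $d$, and $r'$; we may take $\delta \leq 1$. Put $D = d + \delta/2$, and choose $g \sqsubseteq f$ with $\Delta(g) < D$. Then (\ref{standing}) holds for $g$. So some $g' \sqsubseteq g$ satisfies $\Delta(g') \leq d - \delta/2$. Since $g' \sqsubseteq f$, this contradicts the definition of $d$.
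\end{proof}

\section{Applications to non-minimal systems}\label{apps}

\subsection{Embeddings in cubical shifts}

Let $\iota$ be a continuous equivariant map from $(X,T)$ to another system. It is an {\it almost embedding} if every $(T \times T)$-invariant probability measure on $\{(x,y) : \iota(x) = \iota(y)\}$ is supported on the diagonal (see \cite[Proposition 10.1]{M}). Meyerovitch proved that $(X,T)$ almost embeds in $([0,1]^k)^{\Z}$ whenever $\dim(X,T) < k/2$ (\cite[Theorem 10.1]{M}).

\begin{cors}\label{embed}
Let $T$ be a homeomorphism of $X$, and let $k$ be an integer with
\[
k > 4\,\rc(\CP) + 12/\per(T).
\]
Then $(X,T)$ almost embeds in $([0,1]^k)^{\Z}$. If $T$ is distal, then it embeds there.
\end{cors}

\begin{proof}
Theorem \ref{main} gives $\dim(X,T) < k/2$, so there is an almost embedding $\iota$. Suppose that $T$ is distal and that $\iota(x) = \iota(y)$ with $x \neq y$. The orbit closure of $(x,y)$ misses the diagonal and carries an invariant probability measure, which is impossible.
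\end{proof}

\subsection{The radius of comparison vs. mean dimension}

We can now answer Question \ref{mainq} (a).

\begin{cors}\label{pt}
The following statements hold:
\begin{enumerate}
\item[(i)] every aperiodic homeomorphism satisfies $\rc(\CP) \geq \frac{1}{2}\mdim(X,T)$;
\item[(ii)] there is an aperiodic isometry $T$ of a compact metric space $X$ such that $\mdim(X,T) = 0$ and $\rc(\CP) = \infty$.
\end{enumerate}
\end{cors}

\begin{proof}
Statement (i) follows from Theorem \ref{main}, since $\mdim(X,T) \leq \dim(X,T)$ by \cite[Theorem 9.1]{M}. For (ii), take the aperiodic isometry of \cite{DL}, which has mean dimension zero and embeds in no cubical shift. Isometries are distal, so Corollary \ref{embed} shows that the radius of comparison is infinite.
\end{proof}

\subsection{Small boundaries}

A system has the {\it small boundary property} if $X$ has a basis of open sets whose boundaries are null for every invariant probability measure.

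\begin{cors}\label{sbp}
If $T$ is aperiodic and $\rc(\CP) = 0$, then $(X,T)$ has the small boundary property.
\end{cors}

\begin{proof}
We use a Baire category argument, as in \cite{L}. For $\epsilon > 0$, let $\mathcal{G}_\epsilon$ be the set of $f \in \mathrm{C}(X,\R)$ with $\sup_\mu \mu(\{f=0\}) < \epsilon$. As $\kappa \to 0$, the upper semicontinuous functions $\mu \mapsto \mu(\{|f| \leq \kappa\})$ decrease to $\mu(\{f=0\})$. The invariant measures form a compact set, so the suprema converge too. Hence $\mathcal{G}_\epsilon$ is open.

Let $f \in \mathrm{C}(X,\R)$ and $0 < \kappa \leq 1$. By (\ref{cubeform}), there is $g \sqsubseteq c_\kappa \circ f$ with $\Delta(g) < \epsilon$. The function $f + \kappa(g - c_\kappa \circ f)$ is within $2\kappa$ of $f$. It equals $f$ where $|f| \geq \kappa$ and $\kappa g$ elsewhere, so it lies in $\mathcal{G}_\epsilon$. Thus $\mathcal{G}_\epsilon$ is dense.

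By Baire's theorem, the functions whose zero sets are null for every $\mu$ are dense in $\mathrm{C}(X,\R)$. The sets $\{f > 0\}$, for these functions $f$, form the required basis.
\end{proof}

\end{document}
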